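\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ep}{\epsilon}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\wa}{\mathcal{W}}
\newcommand{\ox}{\overline{X}}
\numberwithin{equation}{section}

\begin{document}
\title[A central limit theorem for the shape]{A central limit theorem for the shape in planar first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ball of radius $t$ in first-passage percolation obeys a law of large numbers, but limit laws for its fluctuations have been out of reach. We prove one on the square lattice. For any edge weight distribution with a density and an exponential moment, the perimeter of the convex hull of the ball is asymptotically Gaussian, with variance between $t^{1/8-o(1)}$ and $t^{1/3+o(1)}$. More generally, the support function of the ball fluctuates like a white noise on the circle. Nothing is assumed about the limit shape. We also show, in every dimension, that the extents of the ball in two directions at angle $\theta$ have covariance at most $t^{o(1)}\theta^{-2}$. Some open problems are listed at the end.
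\end{abstract}

\maketitle

\tableofcontents

\section{Theory}
\subsection{The problem of limit laws}
Let $d\ge 2$, and attach i.i.d.~nonnegative weights $\omega_e$ to the nearest-neighbor edges of $\zz^d$. We assume throughout that
\begin{equation}\label{assume}
\text{$\omega_e$ has a density, and $\ee(e^{\lambda \omega_e})<\infty$ for some $\lambda>0$.}
\end{equation}
The passage time $T(x,y)$ is the least total weight of a path from $x$ to $y$, and $B(t):=\{x\in \zz^d: T(0,x)\le t\}$. By the shape theorem~\cite{coxdurrett}, $B(t)/t$ converges to the unit ball $B_0$ of a deterministic norm $\mu$. It is an old problem to describe the fluctuations around this limit; see~\cite{adh}. The existing results are of four kinds.
\begin{enumerate}
\item Central limit theorems hold when the geometry or the weights are degenerate, namely in thin cylinders~\cite{chatterjeedey} and in the critical planar model, where $\mu=0$~\cite{kestenzhang, dlw}.
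\item A few directed models are exactly solvable. Their fronts are described locally by the Airy process~\cite{prahoferspohn}.
\item For the model above there are bounds. At distance $n$ the fluctuations of the passage time are at most of order $\sqrt{n/\log n}$~\cite{bks, dhs}. In the plane they are at least of order $\sqrt{\log n}$, and at least $n^{1/8-\ep}$ in directions where $B_0$ is curved~\cite{newmanpiza, chatterjee, bateschatterjee, dhhx}. A main obstacle to going further is that so little is known about $B_0$. Even for exponential weights in the plane, strict convexity was announced only recently~\cite{openaishape}.
\item In rotationally invariant continuum models the limit shape is a Euclidean ball, and polynomially better upper bounds are now available~\cite{bss, armstrong}. An unrefereed draft, described in~\cite{spece}, claims the variance bound $n^{2/3}$ for such models in the plane.
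\end{enumerate}
The last problem in Chatterjee's paper on lower bounds~\cite{chatterjee} asks for a distributional limit theorem in any of the models treated there. This has recently been achieved for the random assignment problem~\cite{mordant} and announced for the Sherrington--Kirkpatrick model at low temperature~\cite{openaisk}. Our main result is such a theorem for first-passage percolation.

\begin{thm}\label{main}
Let $d=2$, assume \eqref{assume}, and let $P_t$ be the perimeter of the convex hull of $B(t)$. As $t\to\infty$,
\[
\frac{P_t-\ee(P_t)}{\sqrt{\var(P_t)}}
\]
converges in law to the standard Gaussian distribution. Moreover, for every $\ep>0$ and all large $t$,
\[
t^{1/8-\ep}\le \var(P_t)\le t^{1/3+\ep}.
\]
\end{thm}

The theorem covers exponential weights, which give the Eden growth model, as well as uniform and gamma weights. It is a special case of Theorem~\ref{noisethm}, which treats general linear statistics of the support function of $B(t)$ and gives a polynomial rate. To our knowledge these are the first limit laws for the shape of $B(t)$ in the non-critical lattice model. The upper exponent $1/3$ is the one predicted by KPZ scaling, according to which $P_t$ is an average of $t^{1/3}$ nearly independent terms that each fluctuate by $t^{1/3}$. We do not prove the matching lower bound, and we do not obtain the law of a single passage time.

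The idea of the proof is as follows. The passage times from the origin to two lines at angle $\theta$ are dependent because the two geodesics start at the same point. If the starting points are moved apart by a little more than $\theta^{-2}$, the geodesics cannot meet, and the passage times become essentially independent. The move changes each time by only about $\theta^{-1}$, which is integrable up to a logarithm. So the circle of directions can be cut anywhere at a cost of $t^{o(1)}$. This argument never asks how far geodesics wander, and that is why the limit shape does not enter. It gives normality as soon as the variance is polynomially large. The variance bounds are proved in Section~\ref{apps}.

\subsection{Conventions and standard estimates}
The parameter $t$ is large. The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on $d$, on the weight distribution, and on fixed exponents such as $\ep$, $\delta$ and $p$. Unless stated otherwise, they depend on nothing else. We write $|x|$ for the Euclidean norm and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Whenever an exponent $\delta>0$ has been fixed, we put
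\[
M:=\lceil t^\delta\rceil.
\]

A quantity is \emph{negligible} if it is $O(t^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\prec Y$ if, for every $\ep>0$, $|X|\le t^\ep Y$ w.o.p. All vertices and real parameters are tacitly bounded by a fixed power of $t$. A statement that holds w.o.p.~for each of polynomially many choices holds w.o.p.~for all of them at once.

We use two known facts. Under \eqref{assume}, for $|x|\ge 2$ and $s\ge0$,
\begin{gather}
\pp\bigl(|T(0,x)-\ee T(0,x)|\ge s|x|^{1/2}\bigr)\le Ce^{-cs},\label{conc}\\
\mu(x)\le \ee T(0,x)\le \mu(x)+C|x|^{1/2}\log|x|.\label{alex}
\end{gather}
The first is a weak form of the main result of~\cite{dhs}, and the second is due to Alexander~\cite{alexander}.

\begin{lmm}\label{basic}
Fix $\delta>0$. The following hold w.o.p.~for all $e$, $x$ and $y$.
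\begin{enumerate}
\item[(a)] $\omega_e\le M$.
\item[(b)] Every self-avoiding path from $x$ with $n\ge M$ edges has weight at least $cn$.
\item[(c)] $|T(x,y)-\mu(x-y)|\le M(1+|x-y|)^{1/2}$.
\end{enumerate}
\end{lmm}
\begin{proof}
Parts (a) and (c) follow from \eqref{assume}, \eqref{conc} and \eqref{alex}. For (b), choose $\lambda$ with $2d\,\ee(e^{-\lambda\omega_e})\le 1/4$, and let $c=\lambda^{-1}\log 2$. The probability that some self-avoiding path from $x$ with $n$ edges has weight at most $cn$ is then at most $2^{-n}$.
\end{proof}

The last estimate shows that geodesics exist, that the geodesics we consider have polynomial length w.o.p., and that the radius of $B(t)$ has $L^p$ norm at most $Ct$. Also $\|T(x,y)\|_p\le C|x-y|$. So events of negligible probability contribute negligibly to all the expectations below. Since the weights have a density, the geodesic from a vertex to a set is almost surely unique.

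For a unit vector $u$, a level $r\in\rr$ and a vertex $a$, define
\begin{gather*}
H(r)=H_u(r):=\{x\in\zz^d: x\cdot u\ge r\},\qquad b=b(u):=\max_{x\in B_0}x\cdot u,\\
h(a,u):=\max\{(x-a)\cdot u: x\in\zz^d,\ T(a,x)\le t\}.
\end{gather*}
Thus $h(0,\cdot)$ is the support function of $B(t)$. Note that $c\le b\le C$ and $\mu(x)\ge x\cdot u/b$.

\subsection{Moving a source via coupling}\label{movesec}
Both couplings in this paper build a new environment by copying weights from an old one.

\begin{lmm}\label{copy}
Suppose that distinct edges $e_1,e_2,\ldots$ are examined in turn. Each is either discarded or given a destination edge, and no destination is used twice. Suppose that $e_n$ and its fate are determined by $\omega_{e_1},\ldots,\omega_{e_{n-1}}$. Define $\omega'$ by writing each $\omega_{e_n}$ that is not discarded on its destination, and giving all other edges their weights from an independent copy of $\omega$. Then $\omega'$ has the same law as $\omega$.
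\end{lmm}
\begin{proof}
The values $\omega_{e_1},\omega_{e_2},\ldots$ are i.i.d. Take an i.i.d.~environment $\omega''$ and run the same rule, but at step $n$ read the value of $\omega''$ at the destination, or an auxiliary independent weight in case of a discard. The values read are again i.i.d., and given them, the unread values of $\omega''$ are i.i.d. Hence $\omega'$ and $\omega''$ have the same law.
\end{proof}

The edges of $\omega'$ that receive no copied weight are called \emph{fresh}. Primes will denote quantities computed in $\omega'$.

The order of examination comes from two competing growths, as in~\cite{hp}. Take distinct vertices $o$ and $a$, and a real number $K$. Let
\[
U(z):=\min\{T(o,z)+K,\ T(a,z)\}.
\]
Call $z$ \emph{red} if the first term is the smaller one, and \emph{blue} otherwise. Ties have probability zero. The geodesic from $o$ to a red vertex is entirely red, and the geodesic from $a$ to a blue vertex is entirely blue. Visit the vertices in increasing order of $U$, and at each vertex examine the incident edges that have not yet been examined. This is Dijkstra's algorithm. The next vertex, its color and its value of $U$ are determined by the weights already examined. So in Lemma~\ref{copy}, the fate of an edge may depend on these data.

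The next theorem says that moving the source parallel to the target changes the passage time at most diffusively. We were led to look for such an estimate by the title of the draft mentioned above, \emph{Two sources and the fluctuation scale in planar first-passage percolation}. We know that draft only through~\cite{spece}, and we claim no priority for the idea of comparing two sources.

\begin{thm}\label{twosource}
Take any unit vector $u$ and level $r$, and let $\tau_a:=T(a,a+H(r))$. If $|a\cdot u|\le 1$, then $\tau_a-\tau_0\prec (1+|a|)^{1/2}$.
\end{thm}
\begin{proof}
Fix $\delta>0$ and let $D_a:=\tau_a-\tau_0$. First take any $a\ne0$ with $|a\cdot u|\le C$, and a neighbor $a'=a+q$ of $a$. We will show that for every $K$, up to a negligible error,
\begin{equation}\label{onestep}
\ee(D_a-K)_+\le \ee(D_{a'}-K)_+ + CM^3\,\pp(|D_a-K|\le CM^3).
\end{equation}

Run the exploration with $o=0$. In this proof, distance means graph distance. Say that a blue vertex $z$ is \emph{flagged} if there is a vertex $w$ within distance $M^2+2$ of $z$ such that either $w$ is red and was visited before $z$, or $w=0$ and $K\le U(z)+2M$. In both cases
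\begin{equation}\label{flag}
T(0,w)+K\le U(z)+2M.
\end{equation}
Edges examined at red vertices are copied in place. Edges examined at unflagged blue vertices are translated by $q$. Edges examined at flagged vertices are discarded, and so is any edge whose destination is already taken. By Lemma~\ref{copy}, $\omega'$ has the law of $\omega$.

Suppose that the conclusions of Lemma~\ref{basic} hold for $\omega$ and $\omega'$. We claim that a blue vertex $z$ within distance two of a red vertex $x$ is flagged. Indeed, $U(x)\le U(z)+2M$. If the geodesic from $0$ to $x$ has fewer than $M^2$ edges, take $w=0$. Otherwise let $w$ be the vertex $M^2$ steps before $x$ on this geodesic. It is red, and $U(w)\le U(x)-cM^2<U(z)$. This proves the claim. It follows that no two edges compete for a destination. So every edge between two red vertices keeps its weight, and every edge between two unflagged blue vertices passes its weight to its translate.

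Let
\[
m:=\min\{\tau_0+K,\tau_a\},\qquad m':=\min\{\tau_0'+K,\tau'_{a'}\},
\]
and let $y$ be the endpoint of the geodesic that realizes $m$. Then $U(y)\le m$, and $y$ is within distance $C$ of each of the target half-spaces. Let $\gamma$ be the geodesic to $y$ from the source of its own color. There are three cases.

Suppose that $y$ is red. Then $\gamma$ keeps its weights. If $y\in H(r)$, this gives $m'\le m$. If not, then $m=\tau_a$, and both $\tau_0+K$ and $\tau_0'+K$ are at most $m+CM$. So $|D_a-K|\le CM$ and $m'\le m+CM$.

Suppose that $y$ is blue and $\gamma$ has no flagged vertex. Then $\gamma+q$ is a path from $a'$ with the same weight as $\gamma$. As before, $m'\le m$ if $y\in a+H(r)$, and otherwise $|D_a-K|\le CM$ and $m'\le m+CM$.

Finally, suppose that $y$ is blue and $z$ is the last flagged vertex of $\gamma$. Take $w$ as in \eqref{flag}. Follow the geodesic from $0$ to $w$, walk to $z$ in at most $M^2+2$ steps, and follow $\gamma$ to $y$. This shows that $\tau_0+K\le m+CM^3$. Since $\tau_a\le m+CM$, we get $|D_a-K|\le CM^3$. In $\omega'$, the geodesic from $0$ to $w$ keeps its weights, and the part of $\gamma$ strictly after $z$ is translated. Joining these two pieces gives $m'\le m+CM^3$.

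In all cases $m'\le m+CM^3 1_{\{|D_a-K|\le CM^3\}}$. Now $m=\tau_a-(D_a-K)_+$, and $\ee(\tau_a)$ does not depend on $a$. Taking expectations proves \eqref{onestep}.

Now let $a$ be as in the theorem. Choose a self-avoiding path $0=a_0,\ldots,a_n=a$ with $n\le C|a|$ and $|a_j\cdot u|\le C$. Take $p\ge3$. Apply \eqref{onestep} to $a_j$ and $a_{j-1}$, multiply by $p(p-1)K^{p-2}$, and integrate over $K$ from $0$ to a large power of $t$. This gives
\[
\ee(D_{a_j})_+^p\le \ee(D_{a_{j-1}})_+^p+CM^6\,\ee\bigl((D_{a_j})_++M^3\bigr)^{p-2}.
\]
If $Q:=\max_j\|(D_{a_j})_+\|_p$, then $Q^p\le CnM^6(Q+M^3)^{p-2}$, and so $Q\le CM^3\sqrt n$. The negative part of $D_a$ obeys the same bound, because $-D_a$ has the law of $D_{-a}$. Since $p$ and $\delta$ are arbitrary, Markov's inequality completes the proof.
\end{proof}

Moves in the other directions need only Lemma~\ref{basic}. Define
\[
F(x,r):=T(x,H(r))-(r-x\cdot u)_+/b.
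\]
\begin{cor}\label{holder}
For each unit vector $u$, simultaneously for all $x$, $y$, $r$ and $r'$,
\begin{equation}\label{holderF}
F(x,r)-F(y,r')\prec (1+|x-y|+|r-r'|)^{1/2}.
\end{equation}
Moreover, for all $a$,
\begin{equation}\label{holderh}
h(a,u)-h(0,u)\prec (1+|a|)^{1/2}\quad\text{and}\quad h(0,u)-tb\prec t^{1/2}.
\end{equation}
\end{cor}
\begin{proof}
Fix $\delta>0$. Changing a level by at most one changes $F$ by at most $CM$, so it is enough to take union bounds over integer levels. We will use the elementary inequality
\begin{equation}\label{elem}
s-Q(1+s)^{1/2}\ge s_0-Q(1+s_0)^{1/2}-Q^2\qquad (s\ge s_0\ge0,\ Q>0).
\end{equation}
The minimum of $\mu(z-x)$ over $z\in H(r)$ is $(r-x\cdot u)_+/b+O(1)$. So Lemma~\ref{basic}(c) and \eqref{elem} give
\begin{equation}\label{crude}
F(x,r)\prec (1+(r-x\cdot u)_+)^{1/2}.
\end{equation}

Consider \eqref{holderF} with $x=y$ and $r\le r'$. If $x\in H(r)$, it follows from \eqref{crude}. Otherwise every path from $x$ to $H(r')$ enters $H(r)$ at a vertex $z$ with $r\le z\cdot u<r+1$. For all such $z$, \eqref{crude} gives $T(z,H(r'))-(r'-r)/b\prec(1+r'-r)^{1/2}$. Adding $T(x,z)$ and minimizing over $z$ settles this case.

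Next let $r=r'$ and $x\cdot u\le y\cdot u$. If $y\in H(r)$, use \eqref{crude} again. Otherwise $T(x,H(r))$ is the minimum of $T(x,z)+T(z,H(r))$ over the slab $|(z-y)\cdot u|\le1$. By Theorem~\ref{twosource} and Lemma~\ref{basic}, w.o.p.~all such $z$ satisfy
\begin{multline*}
\bigl|T(x,z)+T(z,H(r))-T(y,H(r))-\mu(z-x)\bigr|\\
\le CM(1+\mu(z-x))^{1/2}+CM|x-y|^{1/2}.
\end{multline*}
The minimum of $\mu(z-x)$ over the slab is $(y-x)\cdot u/b+O(1)$. By \eqref{elem}, we get $|F(x,r)-F(y,r)|\le CM^2(1+|x-y|)^{1/2}$. This proves \eqref{holderF}.

Let $r_a:=a\cdot u+h(a,u)$. Then $t-M\le T(a,H(r_a))\le t$ w.o.p., and therefore
\[
h(a,u)=b\,(t-F(a,r_a))+O(M).
\]
The second bound in \eqref{holderh} now follows from \eqref{crude}. By \eqref{holderF}, the difference $\Delta=h(a,u)-h(0,u)$ satisfies $\Delta\prec(1+|a|+|\Delta|)^{1/2}$, which gives the first.
\end{proof}

\subsection{Independence of diverging geodesics}
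Write $\rho(u):=u/b(u)$. The next lemma shows that two passage times are essentially independent when each source has a head start towards its own target.

\begin{lmm}\label{indep}
Fix $\delta>0$. Let $S$ and $S'$ be two sets, of polynomial size, of pairs $(a,u)$. Suppose that for all $(a,u)\in S$ and $(a',u')\in S'$,
\begin{equation}\label{apart}
(a-a')\cdot(\rho(u)-\rho(u'))\ge M(1+|a-a'|)^{1/2}.
\end{equation}
Let $A$ be an increasing event for the vector $(h(a,u))_{(a,u)\in S}$, and let $A'$ be an increasing event for the corresponding vector indexed by $S'$. Then $\pp(A\cap A')-\pp(A)\pp(A')$ is nonnegative and negligible.
\end{lmm}
\begin{proof}
Both events are decreasing in the weights, so the difference is nonnegative by Harris's inequality.

For $(a,u)\in S$, let $\gamma$ be the geodesic from $a$ to $H:=H_u(a\cdot u+h(a,u))$. Define $\gamma'$ and $H'$ in the same way for $(a',u')\in S'$. If $\gamma$ and $\gamma'$ share a vertex, then exchanging their tails gives
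\[
T(a',H)+T(a,H')\le T(a,H)+T(a',H').
\]
On the other hand, \eqref{holderF} shows that w.o.p.
\[
T(a',H)-T(a,H)\ge (a-a')\cdot\rho(u)-\tfrac13 M(1+|a-a'|)^{1/2},
\]
and the same holds with primed and unprimed letters exchanged. Adding these two bounds contradicts \eqref{apart}. So w.o.p.~all the geodesics of $S$ are disjoint from all the geodesics of $S'$.

The path $\gamma$ has weight at most $t$. Hence $h(a,u)$ cannot decrease if the weights off $\gamma$ are changed. So the geodesics of $S$ witness $A$ when it occurs, and those of $S'$ witness $A'$. Outside an event of negligible probability, $A\cap A'$ therefore implies that $A$ and $A'$ occur disjointly. By the van den Berg--Kesten inequality~\cite{bk}, in its version for general product measures~\cite{agh}, disjoint occurrence has probability at most $\pp(A)\pp(A')$.
\end{proof}

\subsection{Cutting the circle}
In this subsection $d=2$. Let $u_\theta:=(\cos\theta,\sin\theta)$, $v_\theta:=(-\sin\theta,\cos\theta)$ and $h(\theta):=h(0,u_\theta)$. For a bounded measurable function $f$ on the circle, let
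\[
X(f):=\int_0^{2\pi}f(\theta)h(\theta)\,d\theta,\qquad \ox(f):=X(f)-\ee X(f),\qquad \sigma(f):=\|\ox(f)\|_2.
\]
Cauchy's formula for the perimeter says that $P_t=X(1)$. We write $\wa_p$ for the $L^p$ Wasserstein distance between the laws of two random variables. The following theorem is the main tool of the paper.

\begin{thm}\label{cut}
Fix $p\ge1$ and $\ep>0$, and let $|f|\le1$. Cut the circle into arcs $I_1,\ldots,I_m$ at points that include an antipodal pair. Let $Y_1,\ldots,Y_m$ be independent, with $Y_i$ distributed as $\ox(f1_{I_i})$. Then
\[
\wa_p\bigl(\ox(f),\,Y_1+\cdots+Y_m\bigr)\le Cmt^\ep.
\]
In particular,
\begin{equation}\label{pyth}
\biggl|\sigma(f)-\biggl(\sum_{i=1}^m\sigma(f1_{I_i})^2\biggr)^{1/2}\biggr|\le Cmt^\ep.
\end{equation}
\end{thm}
If $f$ is supported in an arc of length at most $\pi$, the theorem applies to any subdivision of that arc, since an antipodal cut can be added outside it.

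\begin{proof}
First cut at $\alpha$ and $\alpha+\pi$ only. Let $s(\theta):=\sin(\theta-\alpha)$ and $f_\pm:=f1_{\{\pm s>0\}}$. Take $\delta=\ep/3$. Divide each of the two arcs $J_\pm:=\{\pm s\ge t^{-1/2}\}$ into $O(t)$ pieces of length at most $1/t$, and let $\hat\theta$ be the midpoint of the piece containing $\theta$. For $\theta\in J_\pm$, let $a(\hat\theta)$ be a lattice point nearest to $\pm M^4s(\hat\theta)^{-2}v_\alpha$. Define
\[
X^\pm(g):=\int_{J_\pm}g(\theta)\,h\bigl(a(\hat\theta),u_{\hat\theta}\bigr)\,d\theta.
\]
The function $h(\theta)$ is $Ct$-Lipschitz w.o.p., so \eqref{holderh} gives
\[
h\bigl(a(\hat\theta),u_{\hat\theta}\bigr)-h(\theta)\prec M^2/|s(\theta)|\quad\text{on $J_\pm$}.
\]
The integral of $1/|s|$ over $J_\pm$ is $O(\log t)$. The remaining angles have measure $O(t^{-1/2})$, and for them $h(\theta)-tb(u_\theta)\prec t^{1/2}$. So there are nonrandom numbers $c_\pm$ such that w.o.p.
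\begin{equation}\label{close}
|X(f_\pm)-X^\pm(f)-c_\pm|\le M^3.
\end{equation}

We check \eqref{apart} for the pairs $(a(\hat\theta),u_{\hat\theta})$ coming from $J_+$ and from $J_-$. Take one of each, say $(a,u)$ and $(a',u')$, with sines $s>0>s'$. Let $k=M^4/s^2$ and $k'=M^4/s'^2$. Then $a-a'=(k+k')v_\alpha+O(1)$, while $v_\alpha\cdot\rho(u)\ge cs$ and $v_\alpha\cdot \rho(u')<0$. So the left side of \eqref{apart} is at least
\[
c(k+k')s-C\ge cM^2(k+k')^{1/2}-C,
\]
which is enough for large $t$.

Let $V_\pm:=(X^\pm(f\vee0),X^\pm((-f)\vee0))$. Lemma~\ref{indep} applies to the events $\{V_+\ge x\}$ and $\{V_-\ge x'\}$ for $x,x'\in\zz^2$, where inequalities are coordinatewise. By inclusion-exclusion, the probability that $(\lfloor V_+\rfloor,\lfloor V_-\rfloor)=(x,x')$ differs negligibly from the product of the two marginal probabilities. Since $|V_\pm|\le Ct$ w.o.p., the law of this pair is at negligible total variation distance from the product of its marginals. So $\omega$ can be coupled with two independent environments $\omega^+$ and $\omega^-$ in such a way that $\lfloor V_\pm(\omega)\rfloor=\lfloor V_\pm(\omega^\pm)\rfloor$ w.o.p. By \eqref{close},
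\[
\|X(f_\pm)(\omega)-X(f_\pm)(\omega^\pm)\|_p\le CM^3\le Ct^\ep.
\]
This is the case $m=2$.

If $f$ is supported in an arc of length at most $\pi$ and $\alpha$ lies in that arc, then $f_+$ and $f_-$ are the restrictions of $f$ to the two sides of $\alpha$. So the remaining cuts can be made one at a time. Each costs $Ct^\ep$, because adding an independent variable to both arguments does not increase $\wa_p$.
\end{proof}

Passing from approximate additivity to normality is a familiar step; in first-passage percolation it was used in~\cite{chatterjeedey}. Here the variances of the pieces are unknown, so we first compare their higher moments to their variances.

\begin{lmm}\label{moments}
Fix $p\ge2$ and $\ep>0$. If $|f|\le1$, then $\|\ox(f)\|_p\le C(\sigma(f)+t^\ep)$ and $\sigma(f)\le C(\|\ox(f)\|_1+t^\ep)$.
\end{lmm}
\begin{proof}
Increasing $p$ if necessary, choose an integer $N$ with $2/N+1/p\le\ep$. Let $m=2\lceil t^{1/N}\rceil$. We show by downward induction on $j\le N$ that if $f$ is supported in an arc of length $2\pi m^{-j}$, then
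\[
\|\ox(f)\|_p\le C\bigl(\sigma(f)+m^{2+(N-j)/p}\bigr).
\]
For $j=N$ the left side is bounded, since $\|h(\theta)\|_p\le Ct$. For $j<N$, cut the arc into $m$ equal pieces and apply Theorem~\ref{cut} with $1/N$ in place of $\ep$. By Rosenthal's inequality~\cite{rosenthal},
\[
\|\ox(f)\|_p\le C\Bigl(\sum_i\|Y_i\|_2^2\Bigr)^{1/2}+C\Bigl(\sum_i\|Y_i\|_p^p\Bigr)^{1/p}+Cm^2.
\]
By the induction hypothesis, the second term is at most a constant times the first, plus $Cm^{2+(N-j)/p}$. By \eqref{pyth}, the first term is at most $C\sigma(f)+Cm^2$. This completes the induction, and $j=0$ gives the first claim. The second follows from the first and the inequality $\|Y\|_2\le\|Y\|_1^{1/3}\|Y\|_4^{2/3}$.
\end{proof}

\begin{cor}\label{normal}
Let $Z$ be a standard Gaussian random variable, and fix $\ep>0$. If $|f|\le1$ and $\sigma=\sigma(f)\ge t^{4\ep}$, then $\wa_1(\ox(f),\sigma Z)\le Ct^\ep\sigma^{2/3}$.
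\end{cor}
\begin{proof}
Let $m=\lceil\sigma^{2/3}\rceil$ and $s=2\sigma/\sqrt m$. Note that $mt^\ep=o(\sigma)$, and that $\sigma(f1_I)$ depends continuously on the endpoints of the arc $I$. Cut at $0$ and $\pi$. Then go around the circle from $0$, and make a further cut whenever $\sigma(f1_I)$ reaches $s$ for the current arc $I$. Suppose that this happened $m$ times. Applying \eqref{pyth} to the cuts made up to then would give $2\sigma=s\sqrt m\le\sigma+o(\sigma)$, which is impossible for large $t$. So we obtain at most $m+1$ arcs, each with $\sigma(f1_I)\le s$.

Let the $Y_i$ be as in Theorem~\ref{cut}, and let $\tilde\sigma^2$ be the variance of their sum. Then $|\tilde\sigma-\sigma|\le Cmt^\ep$, and $\ee|Y_i|^3\le Cs^3$ by Lemma~\ref{moments}. The Berry--Esseen theorem in Wasserstein distance~\cite[Chapter~4]{cgs} gives
\[
\wa_1\Bigl(\sum_iY_i,\tilde\sigma Z\Bigr)\le \frac{C}{\tilde\sigma^2}\sum_i\ee|Y_i|^3\le\frac{Cms^3}{\sigma^2}\le C\sigma^{2/3}.
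\]
Theorem~\ref{cut} and the triangle inequality complete the proof.
\end{proof}

\section{Applications}\label{apps}
\subsection{Correlations between directions}
In the solvable models, the front at time $t$ is an Airy process with height scale $t^{1/3}$ and angular scale $t^{-1/3}$. Widom~\cite{widom} showed that the covariance of the Airy process decays like the inverse square of the distance. Undoing the scaling, one expects a covariance of order $\theta^{-2}$ between directions at angle $\theta\gg t^{-1/3}$, with no dependence on $t$. The next theorem proves the corresponding upper bound for the support function, in every dimension.

\begin{thm}\label{covthm}
Let $d\ge2$ and fix $\ep>0$. For all unit vectors $u$ and $u'$,
\[
0\le\cov(h(0,u),h(0,u'))\le Ct^\ep\min\{t,|u-u'|^{-2}\}.
\]
Consequently, if $d\ge3$, the mean width of $B(t)$ has variance at most $t^{o(1)}$.
\end{thm}
\begin{proof}
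The lower bound is Harris's inequality, and the bound $Ct^{1+\ep}$ follows from \eqref{holderh}. So assume that $|u-u'|\ge t^{-1/2}$. Take $\delta=\ep/5$. Let $w:=\rho(u)-\rho(u')$, and note that $c|u-u'|\le|w|\le C$. Let $a$ be a lattice point nearest to $M^4w/|w|^3$. Then \eqref{apart} holds for the directions $u,u'$ with each of the pairs of sources $(a,0)$, $(0,-a)$ and $(a,-a)$. By Lemma~\ref{indep} and the formula
\[
\cov(X,Y)=\iint\bigl(\pp(X\ge x,Y\ge y)-\pp(X\ge x)\pp(Y\ge y)\bigr)\,dx\,dy,
\]
the three corresponding covariances are negligible. Hence, up to a negligible error, the covariance in the theorem equals
\[
\cov\bigl(h(0,u)-h(a,u),\ h(0,u')-h(-a,u')\bigr).
\]
By \eqref{holderh}, this is at most $CM(1+|a|)\le CM^5|u-u'|^{-2}$.

The mean width is twice the average of $h(0,u)$ over the unit sphere. For $d\ge3$, the average of $\min\{t,|u-u'|^{-2}\}$ over $u$ and $u'$ is $O(\log t)$.
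\end{proof}

\subsection{Fluctuations in a typical direction}
From now on $d=2$. To use Corollary~\ref{normal} we need a polynomial lower bound on the variance. As will be seen in Section~\ref{varsec}, this requires $h(\theta)$ to fluctuate by polynomially more than $t^{1/5}$ for many $\theta$. The exponent $1/8$ of~\cite{newmanpiza, chatterjee} would not suffice. We prove the following.

\begin{thm}\label{lower}
Fix $\ep>0$. There are sets of angles $\Theta_t$, with measure tending to $2\pi$, such that for all large $t$ and all $\theta\in\Theta_t$,
\[
\ee|h(\theta)-\ee h(\theta)|\ge t^{1/4-\ep}.
\]
\end{thm}

The proof uses a coupling that pulls two sources apart. It shows that if the fluctuations are at most $L$, then geodesics from sources about $L^2$ apart rarely meet. This confines a near-optimal path to a tube of width about $L^2$. Perturbing the weights in the tube, as in~\cite{chatterjee}, gives roughly $L\ge\sqrt{t/L^2}$.

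We set up notation for the rest of this subsection. We may assume that $\ep<1/10$. Take $\delta=\ep/8$, and let
\[
\zeta:=M^{-3},\qquad k:=M^9,\qquad L:=t^{1/4}M^{-6}.
\]

\emph{Sources.} Write $u=u_\theta$ and $v=v_\theta$. Let $\Theta_t$ be the set of $\theta$ for which there are lattice points $a_1,a_2,\ldots$ with
\[
|a_i\cdot u|\le\zeta,\qquad |a_i\cdot v-2ik|\le k/2.
\]
Almost every $\theta$ lies in $\Theta_t$ for all large $t$. To see this, assume by symmetry that $|\theta|\le\pi/4$. For almost every $\theta$, the denominators of the continued fraction of $\tan\theta$ eventually satisfy $Q_{n+1}\le Q_n^2$. So for large $t$ one of them, say $Q$, lies in $[2M^3,4M^6]$. Among any $Q$ consecutive integers $l$, there is then one for which $l\tan\theta$ is within $2/Q\le\zeta$ of an integer. This gives the points $a_i$. Fix $\theta\in\Theta_t$.

\emph{Targets.} The function $\psi(r):=\ee T(0,H(r))$ is increasing, and $\psi(r+1)\le\psi(r)+C$. So there is a level $r$ within distance one of $\ee h(\theta)$ with $\psi(r+2\zeta)-\psi(r-2\zeta)\le C\zeta$. Fix it, and note that $ct\le r\le Ct$. Let
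\[
\tau_i:=T(a_i,a_i+H(r)),\qquad \Xi_i:=T(a_i,H(r+\zeta))-T(a_i,H(r-\zeta)).
\]
Each $\tau_i$ has the law of $\tau:=T(0,H(r))$, and lies between the two terms in $\Xi_i$. Since $\Xi_i\le CM$ w.o.p.,
\begin{equation}\label{mismatch}
\ee(\Xi_i)\le CM^{-3},\qquad\ee(\Xi_i^2)\le CM^{-2}.
\end{equation}
Let $\gamma_i$ be the geodesic from $a_i$ to $H(r+\zeta)$.

\emph{Lowering weights.} As in~\cite{dep}, write $\omega_e=\Psi(\xi_e)$, where the $\xi_e$ are i.i.d.~standard Gaussians and $\Psi$ is increasing. Since $\omega_e$ has a density, $\Psi'>0$ almost everywhere. Call $e$ \emph{responsive} if
\[
|\xi_e|\le1/\kappa\quad\text{and}\quad\Psi(\xi_e)-\Psi(\xi_e-s)\ge\kappa s\ \text{ for all $s\in[0,1]$}.
\]
Fix a constant $\kappa\in(0,1)$ so small that this has probability at least $7/8$. Then w.o.p.~every self-avoiding path with $M$ edges contains a responsive edge.

The first lemma is where planarity is used.

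\begin{lmm}\label{crossing}
The following holds w.o.p.~for all $i\ne j$ and all $r'\in[r-1,r+1]$. Let $\gamma$ be the geodesic from $a_i$ to $H(r')$.
\begin{enumerate}
\item[(a)] If $w$ precedes $w'$ on $\gamma$, then
\begin{equation}\label{lip}
|w'-w|\le C\bigl(((w'-w)\cdot u)_++M^6\bigr).
\end{equation}
\item[(b)] Let $y\in\gamma$, and let $z$ be a vertex such that
\begin{gather*}
|(y-z)\cdot u|\le M^6,\qquad \operatorname{sign}(j-i)\,(y-z)\cdot v\ge k/2,\\
T(a_j,z)+T(z,H(r'))\le T(a_j,H(r'))+M^6.
\end{gather*}
Then the geodesic $\pi$ from $a_j$ to $z$ shares a vertex with $\gamma$.
\end{enumerate}
\end{lmm}
\begin{proof}
If $w$ precedes $w'$ on $\gamma$, or on $\pi$, the triangle inequality gives
\[
T(w,w')\le T(w,H(r'))-T(w',H(r'))+M^6.
\]
By Lemma~\ref{basic}(c) and \eqref{holderF},
\[
\mu(w'-w)\le((w'-w)\cdot u)_+/b+2M(1+|w'-w|)^{1/2}+M^6.
\]
So \eqref{lip} holds on both $\gamma$ and $\pi$.

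For (b), assume that $j>i$; the other case is symmetric. Extend $\gamma$ to a curve $\Gamma$ by attaching a ray in direction $-u$ at its start and a ray in direction $u$ at its end. By \eqref{lip}, any two points $w,w'\in\Gamma$ satisfy
\begin{equation}\label{lip2}
|(w'-w)\cdot v|\le C\bigl(|(w'-w)\cdot u|+M^6\bigr).
\end{equation}
Extend $\pi$ by a ray in direction $v$ from $a_j$ and a ray in direction $-v$ from $z$. The two extended curves must meet. Since $k=M^9$, the two rays attached to $\pi$ miss $\Gamma$, by \eqref{lip2} with $w=a_i$ and with $w=y$. So $\pi$ itself meets $\Gamma$.

Suppose that a vertex $w$ of $\pi$ is within distance one of the first ray of $\Gamma$. Then $(w-a_j)\cdot u\le3$, so $|w-a_j|\le CM^6$ by \eqref{lip}. This is impossible, because $a_j$ is at distance at least $k$ from that ray. Suppose instead that $w$ is within distance one of the second ray. Then $(z-w)\cdot u\le M^6+2$, so $z$ is within distance $CM^6$ of a point of $\Gamma$. That point and $y$ violate \eqref{lip2}. Hence $\pi$ meets $\gamma$.
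\end{proof}

\begin{lmm}\label{meet}
Suppose that $\ee|\tau-\ee\tau|\le L$, and let $J:=\lceil M^3L^2\rceil$. For every $i$,
\[
\frac1J\sum_{l=2}^{J+1}\pp(\gamma_i\cap\gamma_{i+l}\ne\emptyset)\le\frac CM.
\]
\end{lmm}
\begin{proof}
Take $j>i$ and $K\in\rr$. Let $D_j:=\tau_j-\tau_i$ and $q:=a_{j+1}-a_j$, so that $k\le q\cdot v\le3k$ and $|q\cdot u|\le2\zeta$. Run the exploration of Section~\ref{movesec} with $o=a_i$ and $a=a_j$. Edges examined at red vertices are copied in place, and edges examined at blue vertices are translated by $q$, with one exception. Let $V_R$ consist of $a_i$ and the endpoints of the red destinations used so far. Let $V_B$ consist of $a_{j+1}$ and the endpoints of the blue destinations used so far. An edge is discarded if copying it would bring $V_R$ and $V_B$ within graph distance $2M$ of each other. By Lemma~\ref{copy}, $\omega'$ has the law of $\omega$. Let
\[
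m:=\min\{\tau_i+K,\tau_j\},\qquad m':=\min\{\tau_i'+K,\tau'_{j+1}\},\qquad\Xi:=\Xi_i+\Xi_j.
\]
As in the proof of Theorem~\ref{twosource},
\begin{equation}\label{gainid}
\ee(m-m')=\ee(D_{j+1}-K)_+-\ee(D_j-K)_+.
\end{equation}

\emph{Step 1: almost nothing is lost.} We show that w.o.p.
\begin{equation}\label{noloss}
m'\le m+\Xi\,1_{\{|D_j-K|\le\Xi\}}.
\end{equation}
Let $\gamma$ be the geodesic from one of the two sources to some $H(r')$ with $|r'-r|\le\zeta$. Suppose that all its vertices have the color of that source, and that $U\le m+\Xi$ at its endpoint. We claim that no edge of $\gamma$ is discarded.

Suppose that $\gamma$ is red; the blue case is symmetric. By \eqref{lip}, $\gamma$ does not come within distance $2M+1$ of $a_{j+1}$. So if an edge examined at $y\in\gamma$ is discarded, there is a blue vertex $z$ with $U(z)\le U(y)$ and $|y-z-q|\le2M+2$. By \eqref{holderF},
\begin{align*}
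T(a_j,z)+T(z,H(r'))&\le U(y)+T(y,H(r'))+CMk^{1/2}\\
&\le m+\Xi+CMk^{1/2}\le T(a_j,H(r'))+M^6.
\end{align*}
By Lemma~\ref{crossing}(b), the blue geodesic from $a_j$ to $z$ shares a vertex with the red path $\gamma$. This contradiction proves the claim.

Apply the claim to the geodesic that leads to the first visited vertex of $H(r+\zeta)$. It gives $m'\le m+\Xi$. If $\tau_i+K<\tau_j-\Xi$, then the endpoint of the geodesic realizing $\tau_i$ is red, since otherwise $\tau_j-\Xi_j\le T(a_j,H(r-\zeta))<\tau_i+K$. The claim applies to this geodesic and gives $m'\le m$. The same argument works if $\tau_j<\tau_i+K-\Xi$. This proves \eqref{noloss}.

\emph{Step 2: a near tie gives a gain.} Let $E_K$ be the event that, in $\omega'$,
\[
\gamma_i'\cap\gamma'_{j+1}\ne\emptyset,\qquad|D'_{j+1}-K|\le\kappa/4,\qquad\Xi_i'+\Xi'_{j+1}\le\kappa/4.
\]
Let $G_K$ be the event that $E_K$ occurs, that $m'\le m$, and that any $M$ consecutive edges of $\gamma_i'$ or of $\gamma'_{j+1}$ include a responsive one. We show that
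\begin{equation}\label{gain}
\pp(m-m'\ge\kappa/2)\ge\frac cM\,\pp(G_K).
\end{equation}
On $G_K$, follow $\gamma_i'$ to a common vertex and then follow $\gamma'_{j+1}$ backwards. This walk goes from $V_R$ to $V_B$, so it contains $2M$ consecutive fresh edges. Hence one of the two geodesics contains a run of $M$ consecutive fresh edges. Take the first such run on that geodesic (on $\gamma_i'$ if both qualify), and let $e$ be the first responsive edge in it. Subtract one from $\xi_e'$. This leaves $\omega$, $m$ and the set of fresh edges unchanged, and shortens the geodesic by at least $\kappa$. The new value of $m'$ is at most $m+\kappa/4+\kappa/4-\kappa$.

The geodesic through $e$ remains the unique geodesic from its source to $H(r+\zeta)$. So in the new configuration, $e$ still lies in the first fresh run of one of the two geodesics. Each configuration therefore arises from at most $2M$ choices of $e$. The shift multiplies the Gaussian density by $\exp(\xi'_e-1/2)\ge c$. Summing over $e$ proves \eqref{gain}.

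\emph{Step 3: summing up.} Let
\[
\Phi_j:=\int_{-2ML}^{2ML}\ee(D_j-K)_+\,dK.
\]
By \eqref{noloss}, $\pp(G_K)\ge\pp(E_K)-\pp(|D_j-K|\le\Xi)$, up to a negligible error. The law of $\omega'$ does not depend on $K$, and $\pp(|D_{j+1}|>ML)\le2/M$. So by \eqref{mismatch},
\[
\int_{-2ML}^{2ML}\pp(G_K)\,dK\ge c\,\pp(\gamma_i\cap\gamma_{j+1}\ne\emptyset)-\frac CM.
\]
By \eqref{noloss} and \eqref{mismatch}, the integral of $\ee(m'-m)_+$ over the same range is at most $CM^{-2}$. Combining these bounds with \eqref{gainid} and \eqref{gain}, we get
\[
\pp(\gamma_i\cap\gamma_{j+1}\ne\emptyset)\le CM(\Phi_{j+1}-\Phi_j)+\frac CM.
\]
Since $\ee|D_j-D_{j'}|\le2L$, we have $|\Phi_j-\Phi_{j'}|\le8ML^2$ for all $j$ and $j'$. Averaging over $i<j\le i+J$ completes the proof.
\end{proof}

The remaining argument conditions on a geodesic and then applies Harris's inequality. This device is taken from Dembin, Elboim and Peled~\cite{dep}.

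\begin{proof}[Proof of Theorem~\ref{lower}]
We have $|\tau-t|\le CM(1+|h(\theta)-r|)$ w.o.p., by Lemma~\ref{basic}(a). So it is enough to show that $\ee|\tau-\ee\tau|>L$. Suppose not.

For each integer $n\in[r/3,2r/3]$, let $y_i(n)$ be the first vertex of $\gamma_i$ in $H(n)$, and let $Z_i(n):=y_i(n)\cdot v$. We claim that w.o.p.
\begin{equation}\label{order}
Z_j(n)-Z_i(n)\ge-k/2\quad\text{for all $j>i$}.
\end{equation}
Otherwise, by Lemma~\ref{crossing}(b), $\gamma_j$ meets $\gamma_i$ at or before $y_j(n)$. By uniqueness the two geodesics agree from then on, so $y_j(n)\in\gamma_i$. This contradicts \eqref{lip}.

Let $N=\lceil t\rceil$. By \eqref{lip}, $|Z_i(n)-2ik|\le Ct$ w.o.p. So for $l\le J+1$,
\[
\frac1N\sum_{i=1}^N\bigl(Z_{i+l}(n)-Z_i(n)\bigr)=\frac1N\sum_{i=1}^l\bigl(Z_{N+i}(n)-Z_i(n)\bigr)\le CJk.
\]
By \eqref{order}, the average of $|Z_{i+l}(n)-Z_i(n)|$ over $i\le N$ is also at most $CJk$. Let $W:=MJk$, which is of order $Mt^{1/2}$. Average over $i$, $l$ and $n$, and use Markov's inequality and Lemma~\ref{meet}. We find nonrandom indices $i<j$ such that with probability at least $1-C/M$, the paths $\gamma_i$ and $\gamma_j$ are disjoint, and $|y_j(n)-y_i(n)|\le W+1$ for at least half of the levels $n$.

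For a nonrandom path $\pi$ from $a_i$ to $H(r+\zeta)$, let $A(\pi)$ be the event that some self-avoiding path from $a_j$ to $H(r+\zeta)$ is disjoint from $\pi$, has weight at most $\ee\tau+2ML$, and has at least $r/7$ vertices within distance $W+1$ of $\pi$. The weight of $\gamma_j$ is at most $\tau_j+\Xi_j$, and $\gamma_i$ has at most $Ct$ edges w.o.p. Therefore
\[
\sum_{\pi}\pp\bigl(\{\gamma_i=\pi\}\cap A(\pi)\bigr)\ge1-C/M,
\]
where the sum is over paths with at most $Ct$ edges. The event $A(\pi)$ depends only on the weights off $\pi$, and is decreasing in them. Given the weights on $\pi$, the event $\{\gamma_i=\pi\}$ is increasing in the weights off $\pi$. By Harris's inequality, each term is at most $\pp(\gamma_i=\pi)\pp(A(\pi))$. So $\pp(A(\pi))\ge1-C/M$ for one of these paths $\pi$.

There are at most $CtW$ edges within distance $3W$ of this $\pi$. Subtract $s:=M^{-1}(tW)^{-1/2}$ from $\xi_e$ on all of them. This changes the law of the environment by at most $C/M$ in total variation. A path that witnesses $A(\pi)$ contains $ct/M$ edge-disjoint subpaths with $M$ edges in the perturbed region, and w.o.p.~each of these contains a responsive edge. So its weight drops by at least
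\[
cst/M\ge cM^{-5/2}t^{1/4}>3ML.
\]
Thus $\tau_j<\ee\tau-ML$ with probability at least $1-C/M$ after the perturbation. Before the perturbation, this event has probability at most $1/M$. For large $t$ this is a contradiction.
\end{proof}

\subsection{The variance of the perimeter}\label{varsec}
Define a measure on the circle by
\[
\nu_t(d\theta):=\cov(h(\theta),P_t)\,d\theta.
\]
It is nonnegative by Harris's inequality, and its total mass is $\var(P_t)$. Both bounds below use the convexity of support functions. Since $u_{\theta-s}+u_{\theta+s}=2u_\theta\cos s$, we have for $0\le s\le\pi/2$ that
\begin{equation}\label{convex}
\Delta_s(\theta):=h(\theta-s)+h(\theta+s)-2h(\theta)\cos s\ge0,
\end{equation}
and
\begin{equation}\label{mass}
\ee\int_0^{2\pi}\Delta_s(\theta)\,d\theta=2(1-\cos s)\,\ee(P_t)\le Cs^2t.
\end{equation}

\begin{thm}\label{varthm}
For every arc $A$ of positive length, every $\ep>0$ and all large $t$,
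\[
t^{1/8-\ep}\le\nu_t(A)\le\var(P_t)\le t^{1/3+\ep}.
\]
\end{thm}
\begin{proof}
We begin with the lower bound, where constants may depend on $A$. Let $\eta:=t^{-3/8-\ep}$ and $I(\theta):=[\theta-\eta,\theta+\eta]$. By \eqref{convex},
\[
X(1_{I(\theta)})=2h(\theta)\sin\eta+R(\theta),\qquad R(\theta):=\int_0^\eta\Delta_s(\theta)\,ds\ge0.
\]
By \eqref{mass} and Theorem~\ref{lower}, the angles $\theta\in\Theta_t$ with $I(\theta)\subseteq A$ and $\ee R(\theta)\le C\eta^3t$ fill at least half of $A$. For each of them,
\[
\sigma(1_{I(\theta)})\ge\|\ox(1_{I(\theta)})\|_1\ge\eta t^{1/4-\ep}-C\eta^3t\ge\tfrac12\eta t^{1/4-\ep}.
\]
We can choose $c/\eta$ such angles whose arcs $I(\theta)$ are disjoint. All covariances of the $h(\theta)$ are nonnegative, so $\nu_t(A)$ is at least the sum of $\sigma(1_{I(\theta)})^2$ over these arcs. Hence
\[
\nu_t(A)\ge c\eta t^{1/2-2\ep}=ct^{1/8-3\ep}.
\]

For the upper bound, let $I$ be a dyadic arc of length $\eta=2\pi2^{-j}$, where $j\ge3$. Let
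\[
S_I:=\int_I\Delta_\eta(\theta)\,d\theta=X(1_{I-\eta})+X(1_{I+\eta})-2X(1_I)\cos\eta.
\]
Since $S_I\ge0$, we have $\|S_I-\ee S_I\|_1\le2\ee S_I$. By Theorem~\ref{cut}, the three terms on the right can be made independent at a cost of $Ct^\ep$. Adding an independent centered variable cannot decrease an $L^1$ norm, so $\|\ox(1_I)\|_1\le C(\ee S_I+t^\ep)$. By Lemma~\ref{moments},
\begin{equation}\label{leaf}
\sigma(1_I)\le Ct^\ep\quad\text{whenever $\ee S_I\le1$}.
\end{equation}

Start from the eight arcs with $j=3$, and keep bisecting every arc that has $\ee S_I>1$. By \eqref{mass}, at most $\min\{2^j,C4^{-j}t\}$ arcs of generation $j$ are bisected. So the process stops after $C\log t$ generations and involves at most $Ct^{1/3}$ arcs in all. If $I$ has halves $I'$ and $I''$, then \eqref{pyth} gives
\[
\sigma(1_I)^2\le\Bigl(1+\frac1{\log t}\Bigr)\bigl(\sigma(1_{I'})^2+\sigma(1_{I''})^2\bigr)+Ct^{2\ep}\log t.
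\]
Iterating this inequality, and using \eqref{leaf} for the final arcs, we get $\var(P_t)\le Ct^{1/3+2\ep}\log t$. Since $\ep$ is arbitrary, both bounds follow.
\end{proof}

\subsection{Gaussian fluctuations of the shape}
Gaussian white noise with intensity $\nu_t$ assigns to each test function $f$ a centered Gaussian variable with variance $\int f^2\,d\nu_t$. The final theorem says that the centered support function of $B(t)$ does the same asymptotically.

\begin{thm}\label{noisethm}
Let $d=2$ and assume \eqref{assume}. Let $f$ be a function of bounded variation on the circle that does not vanish almost everywhere, and let $Z$ be a standard Gaussian random variable. For every $\ep>0$,
\[
\var(X(f))=\int f^2\,d\nu_t+O(t^\ep),
\]
and for all large $t$,
\[
\wa_1\biggl(\frac{X(f)-\ee X(f)}{(\int f^2\,d\nu_t)^{1/2}},\,Z\biggr)\le t^{-1/50}.
\]
\end{thm}
\begin{proof}
Constants in this proof may depend on $f$, and we may assume that $|f|\le1$. By the definition of $\nu_t$,
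\[
\int f^2\,d\nu_t-\sigma(f)^2=\frac12\iint(f(\theta)-f(\theta'))^2\,\cov(h(\theta),h(\theta'))\,d\theta\,d\theta'.
\]
Bounded variation gives $\int(f(\theta+s)-f(\theta))^2\,d\theta\le C|s|$. So by Theorem~\ref{covthm}, the right side is at most
\[
Ct^{\ep/2}\int_0^\pi s\min\{t,s^{-2}\}\,ds\le Ct^\ep.
\]
This is the first claim.

The function $f$ is continuous and nonzero at some point, so $|f|\ge c$ on some arc. By Theorem~\ref{varthm} and the first claim, $\sigma(f)\ge t^{1/16-\ep}$ for small $\ep$ and large $t$. Corollary~\ref{normal} now gives
\[
\wa_1(\ox(f)/\sigma(f),Z)\le Ct^\ep\sigma(f)^{-1/3}\le Ct^{-1/48+2\ep}.
\]
Replacing $\sigma(f)$ by $(\int f^2\,d\nu_t)^{1/2}$ changes the left side by at most $Ct^\ep\sigma(f)^{-2}$. Taking $\ep$ small completes the proof.
\end{proof}

Theorem~\ref{main} follows by taking $f=1$ here, and taking $A$ to be the whole circle in Theorem~\ref{varthm}.

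\section{Open problems}
The results above suggest the following questions.
\begin{enumerate}
\item Show that $\var(P_t)=t^{1/3+o(1)}$, and that $t^{-1/3}\nu_t$ converges.
\item Prove a central limit theorem for the number of vertices in $B(t)$. This statistic weights each normal direction by the radius of curvature of $B_0$, and our argument does not exclude a single nearly flat spot that dominates the fluctuations.
\item Allow weight distributions with atoms.
\item For $d\ge3$, decide whether the centered mean width of $B(t)$ converges in law without any normalization.
\item Find the limit law of a single passage time. In the plane, the point-to-point and point-to-line times are expected to have Tracy--Widom limits.
\end{enumerate}

\end{document}
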